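# Hecke fields of newforms of $p$-power level

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix an odd prime $p$, a tame level $N$ and a weight $k\ge2$. We prove that the degree over $\mathbf Q(\mu_{p^\infty})$ of the Hecke field tends to infinity along the twist classes of non-CM newforms of weight $k$ and level $Np^r$. For ordinary forms this is a theorem of Hida. We impose no condition at $p$, so forms of positive slope and supercuspidal forms are included.

## 1. Introduction

This article concerns the size of the Hecke field of a newform whose level is divisible by a high power of $p$. Such a field has a large cyclotomic subfield for local reasons. We show that, in the absence of complex multiplication, it is much larger than that subfield.

To state this precisely, fix an odd prime $p$ and put $F=\mathbf Q(\mu_{p^\infty})$. For a newform $f$, let $F(f)$ be the field generated over $F$ by its Hecke eigenvalues.

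**Theorem 1.** *Fix $N$ prime to $p$, and integers $k\ge2$ and $d\ge1$. Up to twisting by characters of $p$-power conductor, there are only finitely many non-CM newforms $f$ of weight $k$ and level $Np^r$, with $r$ and the Nebentypus arbitrary, such that $[F(f):F]\le d$.*

Hida established this growth along ordinary families [Hi11, Hi14]; see [Hi12] for a related finiteness theorem for abelian varieties. His method starts from a family which is finite over the Iwasawa algebra. Forms of positive slope come with no such family, and supercuspidal forms do not lie on the eigencurve at all. For these forms, the lower bounds known to us either detect only the cyclotomic subfield [Br] or concern the degree over $\mathbf Q$ [Se, BPR].

Brumer [Br] shows that the Hecke field of a newform on $\Gamma_0(Np^r)$ meets $F$ in a field of degree $\gg p^{r/2}$. Theorem 1 therefore has the following consequence.

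**Corollary 2.** *If $A_r$ is a non-CM $\mathbf Q$-simple factor of $J_0(Np^r)^{\rm new}$, then $p^{-r/2}\dim A_r\to\infty$ as $r\to\infty$.*

### 1.1. Overview of the strategy

Suppose there are infinitely many forms as in the theorem. The minimal polynomials over $F$ of their eigenvalues have coefficients which are short sums of roots of unity. Treating these roots of unity as coordinates, we produce a family of eigensystems, finite over a disc, whose eigenvalues are algebraic integers at every $p$-power root of unity. A transcendence argument shows that almost all these specializations are classical.

The main step is local. A family of Galois representations which is de Rham at all roots of unity, with bounded weights and growing conductor, also has de Rham points in higher weights. Comparing weights gives an exact formula for the traces of Hecke operators. We evaluate this formula in weight one and find infinitely many classical forms there. As in Ghate–Vatsal [GV], this forces complex multiplication.

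Rigidity at roots of unity was brought to the subject by Hida. Its combination with Loxton's theorem [Lo] is due to Stubley [St], as is the use of exponential formulas for traces to carry bounds on Hecke fields between weights.

Our proof is independent of the ordinary case. In particular, we do not use finiteness, modulo roots of unity, of Weil numbers of bounded degree over $F$. In the form quoted in [St, §4.2], that assertion fails for the roots of $Y^2-(\zeta+\zeta^{-1})Y+\ell$.

### 1.2. Outline

Section 2 recalls the big Hecke algebra. Section 3 proves the classicality criterion, and Section 4 constructs the family. Section 5 contains the local theorem. These are combined in Section 6.

### 1.3. Notation

We fix $\overline{\mathbf Q}\subset\overline{\mathbf Q}_p$ and normalize $v(p)=1$. The *house* $\|a\|$ of an algebraic number is the largest complex absolute value of a conjugate. The cyclotomic character is $\chi=\omega\langle\chi\rangle$, with $\omega$ the Teichmüller character.

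The ring $\mathcal O$ is the ring of integers of a finite extension $K/\mathbf Q_p$, with uniformizer $\varpi$ and residue field $\mathbf F$. We enlarge it freely, passing to irreducible components when needed. The letter $C$ denotes constants which may change from line to line.

## 2. The big Hecke algebra

Let $\mathbf T$ be the closed algebra generated by the $T_n$, with $n$ prime to $Np$, acting on the completed cohomology $\widetilde H^1$ of modular curves of tame level $\Gamma_1(N)$. Indices of Hecke operators are always prime to $Np$.

The ring $\mathbf T$ is complete, semilocal and Noetherian, and finitely many $T_n$ generate it topologically. It carries an odd two-dimensional pseudorepresentation. A *point* $x:\mathbf T\to\overline{\mathbf Q}_p$ thus has eigenvalues $a_n(x)$ and a semisimple Galois representation $\rho_x$. Eigenforms of level $Np^r$ give points, and points can be twisted by characters of ${\rm Gal}(F/\mathbf Q)$.

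We call $x$ *classical* if $\rho_x$ is a Tate twist of the representation of a newform. We use two facts about points with $\rho_x$ irreducible.

* **(H1)** The eigenspace of $x$ in $\widetilde H^1\otimes\overline{\mathbf Q}_p$ is nonzero ([P1, §6.3], completed for small $p$ in [PT]).
* **(H2)** If $\rho_x$ is de Rham at $p$ with distinct Hodge–Tate weights, then $x$ is classical ([P2, Theorem 1.1.1], with (H1)).

A *curve* is a domain $\mathbf I$, finite over a subring $\mathcal O[[T]]$, together with a nonconstant continuous map $\mathbf T\to\mathbf I$ along which the determinant is constant. We require this determinant to be an integral power of $\chi$ times a finite order character tame at $p$.

Every infinite set of $\overline{\mathbf Q}_p$-points of a curve is Zariski dense. A point is *torsion* if $1+T$ specializes to a root of unity. We use the same word in several variables.

**Lemma 3.** *Suppose a curve passes through a non-CM newform $f$ of weight at least $2$. At all but finitely many of its points, $\rho_x$ is irreducible with infinite projective image. The prime-to-$p$ conductors of the $\rho_x$ are bounded.*

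*Proof.* If $\rho_x$ is irreducible with finite projective image, then either ${\rm tr}^2/\det$ takes values in a fixed finite set, or $\rho_x$ is induced from one of the finitely many quadratic fields unramified outside $Np$. These conditions are closed, as is reducibility. All of them fail at $f$, since $\rho_f$ is irreducible on every open subgroup [Ri, §4].

Some fixed open subgroup of $G_{\mathbf Q}$ has pro-$p$ image under every $\rho_x$. This bounds the Swan conductors away from $p$. ∎

## 3. Eigensystems with integral eigenvalues

In this section we prove a classicality criterion which has no hypothesis at $p$. The proof uses the interpolation determinant method of transcendence theory.

**Theorem 4.** *Let $x$ be a point of $\mathbf T$ with $\rho_x$ irreducible of determinant $\varepsilon\chi^{k-1}$, where $\varepsilon$ has finite order and $k\in\mathbf Z$. Suppose the $a_n(x)$ are integers of a number field $E$, with $\|a_n(x)\|\le n^A$ for some $A$. Then $\rho_x\cong\rho_g(i)$ for some $i\ge0$ and some newform $g$ of weight $k-2i\geq1$.*

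Put $f=\sum_{(n,Np)=1}a_n(x)q^n$ and $\theta=q\,d/dq$. We give $q$-series the $p$-adic supremum norm.

### 3.1. Approximation by quasimodular forms

Let $\mathcal M_D$ be the span of the quasimodular forms of weight at most $D$ on $\Gamma_1(N')$, for a suitable fixed $N'$. Then $\dim\mathcal M_D\ll D^3$. We claim that there are $c>0$ and $f_D\in\mathcal M_D$ with
$$|f-f_D|\ll p^{-cD}.\tag{1}$$

Let $H=1+pM_2(\mathbf Z_p)$. An open modular curve is homotopic to a finite graph, so $\widetilde H^1\otimes K$ is a quotient of a finite sum of copies of $C(H,K)$. For admissible representations, locally analytic vectors are dense and taking them is exact [ST, Theorem 7.1]. By (H1), there is therefore a nonzero eigenvector $v$ for $x$ which lifts to a tuple of locally analytic functions. Truncating Mahler expansions gives vectors $v_D$, images of polynomials of degree at most $D$, with $|v-v_D|\ll p^{-cD}$.

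The $v_D$ are algebraic for $H$, so they come from classical cohomology [Em, Theorem 7.4.2]. Thus $v_D$ is a sum of eigenvectors with eigenvalues $n^ia_n(g)$, where $g$ has level $Np^2$, and both $i$ and the weight of $g$ are $O(D)$. We arrange that $i\ge0$ by taking as coordinates on $H$ either the entries of a matrix or those of its inverse.

If $t\in\mathbf T$ vanishes on all these eigensystems, then $tv_D=0$, and so $|x(t)|\ll p^{-cD}$. To this precision, $x$ factors through the corresponding finite free quotient of $\mathbf T$. Lift it to a linear functional $x_D$ on that quotient. Then $\sum x_D(T_n)q^n$ is a linear combination of the $\theta^ig$, with the terms not prime to $Np$ removed. This proves (1), after rescaling $D$.

For $u\in\mathbf Z_p^\times$ close to $1$, the diamond operator multiplying forms of weight $w$ by $u^w$ is an isometric ring automorphism [Ka, Chapter V]. On the eigensystems above it acts through an element of $\mathbf T$, namely $u$ times a value of the determinant. Passing to the limit, it multiplies $f$ by $u^k$.

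### 3.2. Algebraicity

We show that $f$ is algebraic over $\mathbf C(E_2,E_4,E_6)$. Let $\mathcal V_D$ be spanned by the monomials of degree at most $D$ in $E_2,E_4,E_6,f$. Let $r$ be the dimension of its image modulo $q^X$, where $X\ge2$. We claim that
$$r\ll(D\log X)^3.\tag{2}$$

Take a nonzero $r\times r$ minor of the matrix of coefficients of these monomials. It is an integer of $E$ of house at most $X^{CDr}$.

Write $f$ as a telescoping sum using (1) and multiply out. Each monomial then lies within $p^{CD-cJ}$ of $\mathcal M_J$, for every $J$. Choose $J\gg r^{1/3}$ with $\dim\mathcal M_J\le r/2$. The minor has valuation at least $(cJ-CD)r/2$. Taking its norm to $\mathbf Q$ gives (2).

By Nesterenko's zero estimate [Ne, Theorem 3], a nonzero polynomial of degree at most $D$ in $E_2,E_4,E_6$ vanishes at $q=0$ to order $O(D^3)$.

Suppose $f$ is transcendental. Then some nonzero $\phi\in\mathcal V_D$ vanishes to order $M\gg D^4$. Choose $D'\asymp M^{1/3}$ so that nonzero polynomials of degree at most $D'$ in $E_2,E_4,E_6$ have order less than $M$. The products of the monomials of degree at most $D'$ in these three series with the powers $\phi^i$, $0\le i\le D'/D$, lie in $\mathcal V_{2D'}$. They are linearly independent modulo $q^{M^2}$. So (2) gives $D'/D\ll(\log M)^3$. But $D'/D\gg M^{1/12}$, a contradiction for large $D$.

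We may take the algebraic relation to have coefficients in $E$. The diamond operators show that we may take it to be homogeneous, with $f$ of weight $k$.

### 3.3. Proof of Theorem 4

Consider the field generated by $E_2$ and all congruence modular forms, and its algebraic closure in the Puiseux series in $q$. The derivation $\delta=\partial/\partial E_2$ extends uniquely to this closure.

Let $\sigma$ be a substitution $\tau\mapsto a\tau+b$, with $a,b$ rational and $a>0$. Since $\sigma E_2-a^{-1}E_2$ is modular, we have $\delta\sigma=a^{-1}\sigma\delta$. Also $\theta\sigma=a\sigma\theta$. So $\theta^i\delta^i$ commutes with all the operators $U_\ell$ and $V_\ell$.

Up to scalars, $f$ is the only Laurent series satisfying
$$U_\ell f=0\quad(\ell\mid Np),\qquad (U_\ell+\varepsilon(\ell)\ell^{k-1}V_\ell)f=a_\ell(x) f\quad(\ell\nmid Np).$$
The series $\delta^if$ lies in $\mathbf C(E_2,E_4,E_6,f)$ and is killed by $U_p$. It follows that $\delta^if=c_i\theta^{-i}f$ for constants $c_i$.

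If $c_i\ne0$, then $\theta^{-i}f$ is a quotient of two elements of $\mathcal O_E[[q]]$. Its coefficients are thus integral outside a finite set of primes. For $i>A$ this forces $a_\ell(x)=a_{\ell^2}(x)=0$ for large $\ell$, contrary to $a_\ell^2-a_{\ell^2}=\varepsilon(\ell)\ell^{k-1}$.

Let $i$ be the largest index with $c_i\ne0$. Then $g=\theta^{-i}f$ is killed by $\delta$. It therefore satisfies a homogeneous equation over $\mathbf C[E_4,E_6]$ in which it has weight $k-2i$. Its orbit under ${\rm SL}_2(\mathbf Z)$ in this weight is finite. Since its coefficients grow polynomially, it is a holomorphic modular form for a subgroup of finite index.

Remove the terms $q^n$ with $n$ divisible by one of the exceptional primes. The result is a finite combination of translates of $g$, and has algebraic integer coefficients. By the unbounded denominators theorem [CDT], a modular form for a finite index subgroup with such coefficients is a congruence form. Multiplicative functions which pairwise differ at infinitely many primes are linearly independent. So the coefficients of $g$ agree with those of an eigenform at almost all primes. This eigenform is cuspidal because $\rho_x$ is irreducible. ∎

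**Remark 5.** It suffices in Theorem 4 that the $a_n(x)$ lie in a finite extension $F_0(\mu_{p^\infty})$ of $F$, with $F_0$ a number field. Indeed, they also lie in a finite extension of $\mathbf Q_p$, whereas every infinite subextension of $F_0(\mu_{p^\infty})/F_0$ has infinite local degree at $p$.

## 4. Rigidity at torsion points

Here we construct the family. Write $X=1+T$. In $r$ variables, write $X^\alpha=\prod(1+T_i)^{\alpha_i}$ for $\alpha\in\mathbf Q_p^r$. These elements lie in a fixed algebraic closure of the fraction field of $\mathcal O[[T_1,\dots,T_r]]$.

We use Monsky's theorem [Mo]; see also [Sb]. It says that the Zariski closure of a set of torsion points in ${\rm Spec}\,\mathcal O[[T_1,\dots,T_r]]$ is a finite union of torsion cosets, that is, torsion translates of formal subtori.

We also need the easy prime power case of Loxton's theorem: *an integer of $F$ of house $H$ is a sum of $O(H^2)$ terms $\pm\xi$ with $\xi\in\mu_{p^\infty}$.* To see this, write it as $\sum_{0\le i<p^{m-1}}b_i\zeta^i$, with $\zeta$ of order $p^m$ and $b_i\in\mathbf Z[\mu_p]$. The mean square of its conjugates is the sum of the mean squares for the $b_i$.

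**Lemma 6.** *Let $\mathbf J$ be a domain, finite over a subring $\mathcal O[[T_1,\dots,T_r]]$, and let $t\in\mathbf J$. Suppose that on a dense set of torsion points, $t(x)$ is an algebraic integer of house at most $H$, where $H\ge1$, and of degree at most $d$ over $F$. Then $t$ is a root of a monic polynomial $P_t$ of degree at most $d$, whose coefficients are sums of at most $(2H)^{C}$ terms $\pm\xi X^\alpha$. Here $C$ depends only on $p$ and $d$.*

*Proof.* Write the coefficients of the minimal polynomial of $t(x)$ as short sums of roots of unity. On a dense subset, the degree, the numbers of terms and the signs do not depend on $x$. Replace the roots of unity by new variables $1+T_{r+1},\dots,1+T_{r+m}$, obtaining a polynomial $P$. Each $x$ lifts to a point of the locus $P(t)=0$ in ${\rm Spec}\,\mathbf J[[T_{r+1},\dots,T_{r+m}]]$.

Choose a component $Y$ of the closure of these lifts which dominates ${\rm Spec}\,\mathbf J$. It is finite over its image in the formal torus, and that image is a torsion coset by Monsky's theorem. This coset contains a smaller one which maps to the first $r$ coordinates by a translate of an isogeny. On the smaller coset the new variables have the form $\xi X^\alpha$. A component of its preimage in $Y$ which dominates it maps onto ${\rm Spec}\,\mathbf J$, by dimension. This gives $P_t$. ∎

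We say that a set of points satisfies $(\star)$ if there are $A$ and $d$ such that, at each point, the $a_n(x)$ are algebraic integers of house at most $n^A$ generating an extension of $F$ of degree at most $d$.

**Proposition 7.** *If Theorem 1 is false, there is a curve through a non-CM newform of weight $k$ whose torsion points satisfy $(\star)$.*

*Proof.* As $p$ is odd, we may twist our infinitely many forms so that their Nebentypus is tame at $p$. We may then assume that it is a fixed character $\varepsilon$.

Let $t_1,\dots,t_m$ be Hecke operators generating $\mathbf T$ topologically. As in Lemma 6, infinitely many of the forms give points of a single ring
$$\mathbf T[[T_1,\dots,T_B]]/(P_1(t_1),\dots,P_m(t_m)).$$
The $P_i$ are monic, so this ring is finite over $\mathbf Z_p[[T_1,\dots,T_B]]$. Take a component of the closure of these points containing infinitely many of them. By Monsky's theorem it gives a domain $\mathbf J$, finite over some $\mathcal O[[T_1,\dots,T_r]]$, in which our newforms are a dense set of torsion points.

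Lemma 6 applies to every integral polynomial in the $T_n$, by Deligne's bound. Specializing the polynomials $P_t$ and using the primitive element theorem, we see that the set of all torsion points of $\mathbf J$ satisfies $(\star)$.

Choose one of the newforms $x_0$, translate it to lie over the identity, and choose $t\in\mathbf T$ nonconstant on $\mathbf J$. By going down, each one-dimensional formal subtorus is the image of an irreducible closed subscheme through $x_0$. If $t$ were constant on all of these, the norm of $t-t(x_0)$ would vanish on every such subtorus, and would be zero. So one of them is the required curve. ∎

Let $\mathcal F$ be the fraction field of the group ring $\overline{\mathbf Q}_p[X^\alpha:\alpha\in\mathbf Q_p]$.

**Proposition 8.** *Suppose an infinite set of torsion points of a curve satisfies $(\star)$. Then the $T_n$ generate a finite extension $\mathcal L$ of $\mathcal F$, and*
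$${\rm Tr}_{\mathcal L/\mathcal F}(T_n)=\sum_\alpha c(n,\alpha)X^\alpha.$$
*The $c(n,\alpha)$ are algebraic integers lying in one finite extension of $F$, and $\sum_\alpha\|c(n,\alpha)\|\ll n^C$.*

*Proof.* Let $\mathcal F_0$ be the field generated over $F$ by the $X^\alpha$. By Lemma 6, the $T_n$ generate an extension of $\mathcal F_0$ of degree at most $d$. Its Galois closure meets $\mathcal F$ in $F'\mathcal F_0$, for a finite extension $F'/F$.

The trace lies in $F'\mathcal F_0$ and is a sum of at most $d$ roots of $P_{T_n}$. Hence it lies in the normal ring $\mathcal O_{F'}[X^\alpha]$. For the same reason it is $O(n^C)$ under every complex embedding of $F'$ and every unitary character of the abstract group $\mathbf Q_p$. Parseval's identity bounds $\sum_\alpha|c(n,\alpha)|^2$ in every embedding. It also bounds the number of terms, since a nonzero algebraic integer has mean square at least $1$. ∎

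## 5. Families which are de Rham at torsion points

This section is purely local. We use the following notation.

* $R^+=\mathcal O[[U]]\langle\varpi/U^M\rangle$ and $R=R^+[1/U]$. Their elements are functions on the annulus $\mathcal X=\{0<v(U)\le v(\varpi)/M\}$.
* $T\in R^+$ is a unit times a positive power of $U$, and $s=\log(1+T)$.
* $\mathcal C_n$ is the circle $v(T)=1/\varphi(p^n)$. A statement holds at *generic* points of $\mathcal C_n$ if it holds outside finitely many residue classes.
* A residue class of $\mathcal C_n$ is *resonant* if it contains a torsion point. Outside the resonant classes, $|s|\asymp 1/v(T)$.

To *shrink* is to increase $M$. A nonzero element of $R$ becomes $\varpi^aU^b$ times a unit of $R^+$ after shrinking. In particular it has finitely many zeros.

**Lemma 9.** *Every finite extension of the field $\bigcup_MR[1/p]$ embeds in a field of the same kind, in a variable $U'$ and over a larger $\mathcal O$, so that $U$ becomes a unit times a positive power of $U'$.*

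*Proof.* The field is henselian, with uniformizer $\varpi$ and residue field $\mathbf F((U))$. By Epp's theorem [Ep], after enlarging $\mathcal O$, the extension also has uniformizer $\varpi$, and has residue field $\mathbf F((U'))$. A lift of $U'$ generates it. The minimal equation of this lift reduces to an Eisenstein equation $U'^m+U\cdot(\text{unit})=0$. Put $U=U'^m\tau$. For large $M$ we can solve for the unit $\tau$ by successive approximation. ∎

**Theorem 10.** *Let $V$ be a continuous representation of $G_{\mathbf Q_p}$ on $R^2$, of determinant $\varepsilon\chi^{k-1}$ with $\varepsilon$ tame of finite order. Suppose that:*

1. *at every torsion point $x$, the representation $V_x$ is de Rham, with Hodge–Tate weights in a fixed finite set;*
2. *the order of the image of wild inertia on $D_{\rm pst}(V_x)$ tends to infinity as $x$ runs through the torsion points.*

*Then, after shrinking and passing to a finite cover, the Sen weights of $V$ are*
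$$\tfrac{k-1}2\pm\left(as+\tfrac h2\right)$$
*for a constant $a\ne0$ and an integer $h\ge0$. For every integer $j\ge0$, there are infinitely many points $y$ with $as(y)=j/2$ at which $V_y\otimes\langle\chi\rangle^{j/2}$ is de Rham.*

The theorem is a nonlinear relative of the universal norm theorem of Perrin-Riou and Berger [Be05]. Our de Rham points have no accumulation point in $\mathcal X$, so results on affinoid families, such as those of [Co], do not apply.

### 5.1. Modules on a circle

Let $K_1=\mathbf Q_{p^2}(\mu_p)$, and assume $\mathbf Z_{p^2}\subset\mathcal O$. The field $K_1$ contains the three quadratic extensions of $\mathbf Q_p$. Let $\lambda$ run through the four homomorphisms $G_{K_1}\to\mathbf Z_p$ coming from the cyclotomic $\mathbf Z_p$-extension and the three anticyclotomic ones. Let $\eta$ run through the characters $G_{K_1}\to\mu_{p^2-1}$.

We shrink so that wild inertia acts nontrivially at every torsion point $x\in\mathcal C_n$. Since $p$ is odd and $\varepsilon$ is tame, the Weil–Deligne representation is then a sum of characters or is induced from a quadratic extension. Its traces on inertia lie in $K(x)$, which has degree $O(p^n)$. So the image of wild inertia has order $O(p^n)$.

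Using Lemma 9, replace $1+T$ by a fixed $p$-power root. The inertia group of $K_1$ then acts through
$$\eta_+(1+T(x))^{e\lambda}\oplus\eta_-(1+T(x))^{-e\lambda}.\tag{3}$$
Here $\eta_\pm$, $\lambda$ and $e\in\mathbf Z$ depend on $x$, and $p^n|e|_p\to\infty$. For $p=3$, a further cubic character from $\mathbf Q_3(\mu_3)$ may occur. It is trivial modulo $\varpi$ and does not affect the congruences below.

By Bellovin [Bel, Theorem 1.1], a representation over $R$ has a projective $(\varphi,\Gamma)$-module on a relative annulus $0<v(\pi)\le b\,v(U)$, compatible with specialization. Apply this to $V\otimes\langle\chi\rangle^{(1-k)/2}$, and to the characters $\eta$ and $(1+T)^\lambda$. For these characters we take $\mathcal O=\mathbf Z_{p^2}$ and $U=T$, and then extend scalars. Over $K_1$ the annulus splits into two copies, and we fix one.

Replace $1+T$ by a $p^i$-th root and $\lambda$ by $p^i\lambda$, with $i$ large. All these modules are then defined on the circle $|\pi|=|T|$. Put $z=\pi/T$. The reduction of $R\langle z^{\pm1}\rangle$ modulo $\varpi$ is a principal ideal domain, so after shrinking the modules are free over $R\langle z^{\pm1}\rangle$.

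Let $D$ be the module of rank two. Its Sen weights are $\pm\sqrt S$ for an analytic function $S$ on $\mathcal X$. Put
$$\mathcal A^+=R^+\langle z,1/(z^q-z)\rangle,\qquad\mathcal A=\mathcal A^+[1/U],$$
where $q$ is a power of $p$. From now on, shrinking may also increase $q$.

Let $\gamma$ act by $1+\pi\mapsto(1+\pi)^{1+p}$. It is the identity on $\mathcal A^+/U$. On generators of the rank one modules it acts by elements $c_\eta$ and $c_\lambda$. By continuity of the action, these lie in $1+U\mathcal A^+$ after shrinking.

Let $Z$ be an orbit of $\zeta\mapsto\zeta^{1+p}$ on the primitive $p^n$-th roots of unity. For $y\in\mathcal C_n$ put $z_\zeta=(\zeta-1)/T(y)$. For $c\in1+U\mathcal A^+$ and generic $y$, define
$${\rm wt}(c)=\frac1{p^{n-1}\log(1+p)}\sum_{\zeta\in Z}\log c(y,z_\zeta).$$
This is the Sen weight at $\pi=\zeta-1$ of a line on which $\gamma$ acts by $c$. Thus ${\rm wt}(c_\eta)=0$ and ${\rm wt}(c_\lambda)=\pm w_\lambda s$. The constant $w_\lambda$ is nonzero by Sen's theorem, since $\lambda$ is infinitely ramified.

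Write $\Lambda_\nu=\mathbf F(z)[U]/U^\nu$. The ring $\mathcal A^+$ maps to it, with $\varpi/U^M\mapsto0$.

**Lemma 11.** *Let $c_1,c_2\in1+U\mathcal A^+$, and suppose $c_1\gamma(u)=c_2u$ for a unit $u\in\Lambda_\nu$. Then at generic points of $\mathcal C_n$, for $n\ge n_0(M)$,*
$$|{\rm wt}(c_1)-{\rm wt}(c_2)|\le C(1+p^n/\nu).$$
*The constant is independent of $c_1,c_2,u,\nu$ and of shrinking.*

*Proof.* Lift $u$ to a unit of $\mathcal A^+$, increasing $q$. Then $c_1\gamma(u)/c_2u=1+g$ with $g\in(\varpi/U^M,U^\nu)$, and ${\rm wt}(\gamma(u)/u)=0$. At $y$, the Gauss norm of $\log(1+g)$ is $O(1+p^n/\nu)$.

It remains to see that averaging over $Z$ is bounded. A function of Gauss norm at most $1$ agrees at the $z_\zeta$ with an integral polynomial in $z$ of degree less than $p^{n-1}$. For $i<p^{n-1}$, the sum $\sum_Z(\zeta-1)^i$ is divisible by $p^{n-1}$, and $|T(y)|^{-i}\le p$. ∎

**Lemma 12.** *Let $c=(c_\eta/c_{\eta'})c_\lambda^e$ with $e\ne0$. There is an integer $m\le C/|e|_p$ such that:*

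1. *no unit $u\in\Lambda_m$ satisfies $c\gamma(u)=u$;*
2. *$c\gamma-1$ is bijective on $\mathcal A/\varpi$, and $U^m(c\gamma-1)^{-1}$ preserves the image of $\mathcal A^+$.*

*Proof.* Given a solution in $\Lambda_\nu$, apply Lemma 11 with $p^n\asymp\nu$. Since $|{\rm wt}(c)|\asymp|e|_pp^n$, we get $\nu\ll1/|e|_p$. This proves the first claim.

For the second, extension of scalars reduces us to $\mathcal O=\mathbf Z_{p^2}$ and $U=T$. Let $\zeta$ have large order $p^n$, and put
$$B_n=\mathbf Z_{p^2}[\zeta]\langle z,1/(z^q-z)\rangle,\qquad T=(\zeta-1)/z.$$
On $B_n$, the operator $(c\gamma)^{p^{n-1}}$ is multiplication by a function whose logarithm is a nonzero constant times $s$. Now $s$ has no zeros there, because $z$ avoids the residue classes of $\mathbf F_p$. So $c\gamma-1$ is invertible on $B_n[1/p]$.

For $\nu=\varphi(p^n)-M$ we have $B_n/T^\nu=\mathcal A^+/(p/T^M,T^\nu)$. Take $\nu>m$. By the first claim, $T^m(c\gamma-1)^{-1}$ preserves $B_n$. We can therefore solve $(c\gamma-1)u=T^mg$ integrally modulo $T^\nu$, and iteration gives an exact solution in characteristic $p$. Injectivity follows from the first claim. ∎

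### 5.2. Splitting the family

Let $\mathcal G$ be the completion of $\mathbf C_p(z)$ for the Gauss norm. For a torsion point $x\in\mathcal C_n$ with $n$ large, put $\nu_x=\lfloor v(\varpi)/(2v(U(x)))\rfloor\asymp p^n$. For $\nu\le\nu_x$ we have
$$\mathcal O_{\mathcal G}/U(x)^\nu=(\mathcal O_{\mathbf C_p}/U(x)^\nu)\otimes_{\mathbf F[U]/U^\nu}\Lambda_\nu.$$
The first factor is flat, hence free, over $\mathbf F[U]/U^\nu$. Taking coordinates in a basis gives the following principle.

**Descent.** *If a system of linear equations in $\gamma$, with coefficients in $\mathcal A^+$, has a nonzero solution over $\mathcal G$ at $x$, then it has a solution over $\Lambda_{\nu_x}$ which is nonzero modulo $U$.*

By (3), twisting $V_x|_{G_{K_1}}$ by the inverse of either character produces a crystalline period. Such periods are $\Gamma$-invariants of the $(\varphi,\Gamma)$-module with $t=\log(1+\pi)$ inverted [Be02, Theorem 3.6]. They extend to our circle: the space of periods is $\varphi$-stable, and if $\varphi(v)$ is meromorphic on an annulus, then $v$ is meromorphic on its image under $\varphi$.

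So $D_x$ has nonzero meromorphic sections $v_\pm$ with
$$\gamma v_\pm=(1+p)^{(1-k)/2}c_\pm v_\pm,\qquad c_\pm=c_{\eta_\pm}c_\lambda^{\pm e}.\tag{4}$$
For large $n$ they span distinct lines, by descent and Lemma 12(1).

**Proposition 13.** *After shrinking, $D\otimes\mathcal A$ is the sum of two $\gamma$-stable lines $L$ and $L'$, which specialize at every torsion point to the two lines of (4). There is a constant $a\ne0$ such that $|S-a^2s^2|\ll|s|$ at generic points of all the $\mathcal C_n$.*

*Proof.* By continuity, $D\otimes\mathbf F(z)((U))$ has a $\gamma$-stable lattice. After shrinking, we may thus choose a basis of $D\otimes\mathcal A$ in which $\gamma$ has matrix in ${\rm GL}_2(\mathcal A^+)$.

Fix one torsion point $x_0$ with $p^n|e|_p$ very large. Put $\nu=\nu_{x_0}$, and let $m$ be as in Lemma 12 for $(c_+/c_-)^{\pm1}$. Then $\nu/m$ is as large as we like.

Apply descent to (4), lift, and shrink. We obtain vectors $v_\pm\in(\mathcal A^+)^2$, nonzero in $\mathbf F(z)^2$, with $\gamma v_\pm\equiv c_\pm v_\pm\bmod U^\nu$. By Lemma 12(1) they are not proportional over $\Lambda_m$. After shrinking they form a basis over $\mathcal A$, in which $\gamma$ is congruent to ${\rm diag}(c_+,c_-)$ modulo $U^{\nu-m}$.

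The line spanned by $v_++gv_-$ is stable exactly when
$$(c_-/c_+)\gamma(g)-g=U^{\nu-m}Q(g,\gamma g),$$
for a certain polynomial $Q$ over $\mathcal A^+$. Lift the inverse in Lemma 12(2) and shrink. The left side then has a right inverse with denominator $U^m$. As $\nu>2m$, the contraction principle gives a solution $g\in\mathcal A^+$, divisible by $U$. This constructs $L$, and $L'$ is constructed in the same way. They have generators on which $\gamma$ acts by $c\equiv c_+$ and $c'\equiv c_-$ modulo $U^{\nu-m}$.

Now let $x\in\mathcal C_n$ be any torsion point with $n$ large. A third stable line in $D_x\otimes\mathcal G$ would give a nonzero solution of $c'\gamma(u)=cu$, contrary to descent and Lemma 12(1). So the lines of (4) at $x$ are $L_x$ and $L'_x$.

Descent and Lemma 11 now show that ${\rm wt}(c)=\pm e w_\lambda s+O(1)$ at generic points of both $\mathcal C_n$ and $\mathcal C_{n+1}$, where $e$ and $\lambda$ belong to $x$. Since $S={\rm wt}(c)^2$, there are bounded constants $A_n$ with $|S-A_ns^2|\ll|s|$ generically on both circles. Hence $|A_n-A_{n+1}|\ll p^{-n}$. Their limit $a^2$ gives the stated estimate.

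Finally, return to the element $c_+$ belonging to $x_0$. For large $n$, Lemma 11 gives
$$|{\rm wt}(c)-{\rm wt}(c_+)|\le Cp^n/(\nu-m)<|{\rm wt}(c_+)|,$$
by the choice of $x_0$. So $a\neq0$. ∎

**Lemma 14.** *For large $B$, the function $S$ has an analytic square root $\Theta$ on $\mathcal U=\{|s|\ge B\}$ such that $\Theta-as$ and $d\Theta/dU$ are bounded.*

*Proof.* After shrinking, $|ds/dU|$ is bounded above and below. So $(S-a^2s^2)/s$ has simple poles at the torsion points, with bounded residues by hypothesis 1.

Subtract the polar parts on the closed annulus between $\mathcal C_n$ and $\mathcal C_{n+1}$. By Proposition 13 and the maximum principle, what remains is uniformly bounded. Thus
$$|S-a^2s^2|\ll|s|/\rho,$$
where $\rho$ is the distance to the nearest torsion point. Since $|s|\ll\rho$ when $\rho$ is small, we get $|S-a^2s^2|\ll\max(1,|s|)$.

The binomial series now defines $\Theta$, with $\Theta-as$ bounded. The function $s$ is uniformly Lipschitz on small discs, so $\mathcal U$ contains a disc of fixed radius about each of its points. Cauchy's estimate bounds the derivative. ∎

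After shrinking, $\mathcal U$ is connected: it is $\mathcal X$ with some discs removed from the resonant classes.

### 5.3. A residue which is constant

Fix a basis of $D$ over $R\langle z^{\pm1}\rangle$. After shrinking and reordering the basis, $L$ has a generator $(1,g)$ with $g\in\mathcal A$. Let $\gamma$ act on this generator by $c$. Let the infinitesimal generator $\nabla$ of $\Gamma$, which is $t\,d/dt$ on functions, act on it by $b$.

Let $\Delta$ be the disc $|z-1|<1$, and set
$$J(y)={\rm Res}_\Delta\Big(b\,\frac{dt}t\Big).$$
Here ${\rm Res}_\Delta$ is the sum of the residues in $\Delta$, extended by continuity from $\mathbf C_p(z)\,dz$ to $\mathcal G\,dz$. The function $J$ plays the role of Robba's exponent of a rank one $p$-adic differential equation.

For each orbit $Z$, we have ${\rm wt}(c)=\sigma_Z\Theta$ at generic points of $\mathcal C_n$, with $\sigma_Z=\pm1$. The line $L'$ has the opposite signs. If $y$ is not in a resonant class, then $t$ has no zeros in $\Delta$. If $y$ is in a resonant class $\mathcal R\subset\mathcal C_n$, then its zeros in $\Delta$ form one orbit $Z$, and we put $\sigma_{\mathcal R}=\sigma_Z$.

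**Proposition 15.** *There is a constant $J_0$ such that $J=J_0+\sigma_{\mathcal R}\,p^{n-1}\Theta$ on $\mathcal R\cap\mathcal U$, for every resonant class $\mathcal R\subset\mathcal C_n$.*

*Proof.* Define $\widetilde J$ on $\mathcal U$ to be $J$ outside the resonant classes, and $J-\sigma_{\mathcal R}p^{n-1}\Theta$ on $\mathcal R\cap\mathcal U$. We show that it is constant.

*Step 1: $\widetilde J$ is analytic.* Work on a closed annulus containing $\mathcal C_n$ and no other $\mathcal C_{n'}$. Let $\Phi(\pi)$ be the $p^n$-th cyclotomic polynomial in $1+\pi$. Then $t/\Phi$ is a unit on the circle $|z|=1$. The Mittag-Leffler decomposition gives
$$b\,\frac{dt}t=(\beta+\beta_0)\frac{d\pi}{\Phi},\qquad \beta=\sum_{i\ge1}\beta_i(y)(z-1)^{-i},$$
with $\beta_0$ regular on $\Delta$. By the residue theorem,
$$J=-\sum_{z_\zeta\notin\Delta}\frac{\beta(z_\zeta)}{\Phi'(\zeta-1)}+\sum_{z_\zeta\in\Delta}\frac{\beta_0(z_\zeta)}{\Phi'(\zeta-1)}.\tag{5}$$

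The function $G_\zeta=\beta(z_\zeta)/\Phi'(\zeta-1)$ is analytic in $y$ away from the classes where $z_\zeta\in\Delta$. At generic points of $\mathcal C_n$ we have $b(z_\zeta)=\sigma_Z\Theta$, and so
$$G_\zeta=\sigma_Z\Theta-\beta_0(z_\zeta)/\Phi'(\zeta-1).$$
This formula continues $G_\zeta$ to the parts of those classes lying in $\mathcal U$. By (5), $\widetilde J=-\sum_\zeta G_\zeta$.

*Step 2: $|d\widetilde J/dU|\ll v(T)$.* Let $\partial$ be differentiation in $U$ with $\pi$ fixed. It commutes with $\gamma$, and $\partial c/c$ is bounded. From
$$b=\lim_{i\to\infty}\frac{c\,\gamma(c)\cdots\gamma^{p^i-1}(c)-1}{p^i\log(1+p)}$$
we get
$$\partial b=\lim_{i\to\infty}\frac1{p^i\log(1+p)}\sum_{l<p^i}\gamma^l(\partial c/c).$$
Since $\gamma$ preserves $\Delta$ and $dt/t$, it follows that
$$\frac{dJ}{dU}=\frac1{\log(1+p)}{\rm Res}_\Delta\Big(\frac{\partial c}c\,\frac{dt}t\Big).$$
The Gauss norm of $t$ on our circle is $\asymp1/v(T)$, so this is $O(v(T))$. The derivative of $p^{n-1}\Theta$ obeys the same bound, by Lemma 14.

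*Step 3: an analytic function $G$ on $\mathcal U$ with $|G|\ll v(T)$ is zero.* Put $\kappa=-\log_pv(T)$ and $s_i=((1+T)^{p^i}-1)/p^i$. Then $|s_i|\le p^i$ everywhere, and $|s_i|=|s|$ when $i\ge\kappa+1$. Set
$$W_m=\sum_{i=1}^m\frac{\log_p|s_i|}i,\qquad H_m=\sum_{i=1}^m\frac1i.$$

Choose $B'\ge B$ bounding $|s|$ on the inner circle of $\mathcal X$. On that circle, and wherever $|s|=B$, we have $W_m\le\kappa+1+H_m\log_pB'$. Wherever $\kappa\ge m$, we have $W_m\le\kappa$.

Apply the maximum principle to $G^{m!}\prod_{i\le m}s_i^{m!/i}$ on the affinoids $\mathcal U\cap\{\kappa\le m'\}$, for $m'\ge m$. It gives
$$\log_p|G|+W_m\le C+H_m\log_pB'$$
throughout $\mathcal U$, with $C$ independent of $m$. At a fixed point $y$ we have $W_m=H_m\log_p|s(y)|+O(1)$. As $H_m\to\infty$, we conclude that $G(y)=0$ whenever $|s(y)|>B'$. Hence $G=0$.

Steps 2 and 3 show that $d\widetilde J/dU=0$, and $\mathcal U$ is connected. ∎

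### 5.4. Proof of Theorem 10

By (5), $J$ is analytic on the whole of each resonant class. Proposition 15 therefore extends $\Theta$ analytically to $\mathcal X$. The function $\Theta-as$ is bounded, and takes only finitely many values at the torsion points. A nonzero bounded function defined over $K$ has finitely many zeros, so $\Theta-as$ is constant. Changing the signs of $a$ and $\Theta$ if necessary,
$$\Theta=as+h/2,\qquad h\in\mathbf Z_{\ge0},\quad h\equiv k-1\bmod 2.$$

Proposition 15 applies equally to $L'$. Exchanging the lines if necessary, we may assume that $\sigma_{\mathcal R}=+1$ for infinitely many $\mathcal R$.

Let $y$ lie in such a class, with $as(y)=j/2$ for an integer $j\ge0$. Suppose that $g(y,\cdot)$ is meromorphic on $\Delta$, with $P_y$ poles. Clearing its denominator extends $L_y$ to a saturated line over $\Delta$. At each of the $p^{n-1}$ zeros of $t$ in $\Delta$, this line has a Sen weight $w_\zeta=\pm(h+j)/2$, and
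$$J(y)=\sum_\zeta w_\zeta-P_y.$$
Comparing with Proposition 15 gives
$$P_y+(h+j)\cdot\#\{\zeta:w_\zeta<0\}=-J_0.\tag{6}$$

At torsion points, $g$ is meromorphic by Proposition 13. So $-J_0$ is a nonnegative integer, and $P_x\le-J_0$ for infinitely many $x$.

Write the polar part of $g$ on $\Delta$ as $\sum_{i\ge1}g_i(z-1)^{-i}$, with $g_i\in R$. By Kronecker's criterion, it is rational of degree at most $-J_0$ exactly when all minors of size $1-J_0$ of the Hankel matrix $(g_{i+l-1})$ vanish. These minors are elements of $R$ with infinitely many zeros, so they vanish identically. Hence $g(y,\cdot)$ is meromorphic on $\Delta$ for every $y$.

Fix $j>0$; the case $j=0$ is the hypothesis. For large $n$, each resonant class of $\mathcal C_n$ contains a point $y$ with $as(y)=j/2$. If $\sigma_{\mathcal R}=+1$ and $n$ is large, then (6) shows that some $w_\zeta$ is the larger weight $(h+j)/2$.

The completion of $D_y$ at $\pi=\zeta-1$ is Fontaine's module $D_{\rm dif}^+$. We have found in it a saturated $\nabla$-stable line of the larger weight. An eigenvector for the smaller weight always lifts, by recursion on powers of $t$. So this module is a sum of two stable lines. After twisting by $\langle\chi\rangle^{(k-1+j)/2}$ their weights are integers, and the connection is trivial once $t$ is inverted. By Fontaine's criterion [Be02, §5], $V_y\otimes\langle\chi\rangle^{j/2}$ is de Rham. ∎

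## 6. Proof of the main theorem

Suppose that Theorem 1 is false. Let $\mathbf I$ be the curve of Proposition 7, with determinant $\varepsilon\chi^{k-1}$. By Lemma 3, we may enlarge $N$ so that it is divisible by all the prime-to-$p$ conductors along $\mathbf I$.

### 6.1. Passing to the boundary

By Lemma 3, Theorem 4 and Remark 5, all but finitely many torsion points are classical, with Hodge–Tate weights in $[0,k-1]$. Bounding the order of wild inertia on $D_{\rm pst}$ bounds the level. There are finitely many newforms of bounded weight and level, and the curve is nonconstant. So this order tends to infinity along the torsion points.

By Lemma 9, $\mathbf I$ embeds in a ring $R^+$. Realize the pseudorepresentation over ${\rm Frac}(\mathbf I)$ in a basis diagonalizing complex conjugation. The diagonal entries lie in $\mathbf I$. The two off-diagonal entries generate fractional ideals whose product lies in $\mathbf I$. After rescaling a basis vector by a power of $\varpi$ and shrinking, we obtain a continuous representation over $R$. Theorem 10 applies to it and provides $a$ and $h\le k-1$. We normalize $a$ so that $s=\log X$ for the original coordinate $X$ on $\mathbf I$.

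Choose a continuous homomorphism $u:\mathbf Q_p\to1+\mathfrak m_{\overline{\mathbf Q}_p}$ with $a\log u(1)=1/2$. For $j\in\mathbf Z$, let $\mathbf I_j$ be the curve obtained by twisting by $\langle\chi\rangle^{j/2}$ and changing the coordinate by
$$X_j^\alpha=u(\alpha)^{-j}X^\alpha.$$
Its Hecke operators are $\langle n\rangle^{j/2}T_n$, its determinant is $\varepsilon\omega^{-j}\chi^{k-1+j}$, and its torsion points are those with $as=j/2$. By Theorem 10 and (H2), for every $j\ge0$ infinitely many torsion points of $\mathbf I_j$ are classical. They have the form $\rho_g(i)$, with $g$ of weight $h+j+1$ and $i=(k-1-h)/2\ge0$.

### 6.2. Bounded degree in higher weight

We claim that these classical points $y$ of $\mathbf I_j$ satisfy $(\star)$. Only the bound on degrees needs proof.

Let $t$ be one of the finitely many Hecke operators generating $\mathbf T$, viewed on $\mathbf I_j$. Let $P$ be its monic minimal polynomial over $\mathcal F$. By Lemma 6 for $\mathbf I$, the coefficients of $P$ lie in $\overline{\mathbf Q}_p[X_j^\alpha]$.

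Let $\partial$ be a derivation of $\overline{\mathbf Q}_p$ over $\overline{\mathbf Q}$, and apply it to the constants appearing in $P$. At our points both $t(y)$ and the $X_j^\alpha(y)$ are algebraic. So $(\partial P)(t)$ vanishes at infinitely many points, and hence identically. As $\partial P$ has smaller degree than $P$, it is zero. The constants in $P$ are therefore algebraic, and $t(y)$ has bounded degree over $F$.

A Galois conjugate of the classical point $y$ is again a point of $\mathbf T$. If it agrees with $y$ on the generators, it equals $y$. So the values of the generators generate the field of all the $a_n(y)$. This proves the claim.

Proposition 8 now applies to every $\mathbf I_j$ with $j\ge0$. The fields $\mathcal F$ and $\mathcal L$ do not depend on $j$, and the trace of the $n$-th Hecke operator on $\mathbf I_j$ is
$$\sum_\alpha c(n,\alpha)\,w(n,\alpha)^jX_j^\alpha,\qquad w(n,\alpha)=\langle n\rangle^{1/2}u(\alpha).\tag{7}$$
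Consider only pairs with $c(n,\alpha)\ne0$. Since $cw^j$ is integral for all $j\ge0$, each $w(n,\alpha)$ is an algebraic integer. The cases $j=0,1$ show that all the $c$ and $w$ lie in one finite extension $F'$ of $F$. We include in $F'$ the values of $\varepsilon$ and $\omega$.

Let $\tau$ be any complex conjugation of $\overline{\mathbf Q}$. At our classical points it inverts the $X_j^\alpha$ and multiplies the $n$-th eigenvalue by $(\varepsilon\omega^{-j})(n)^{-1}$. These substitutions, together with $\tau$ on constants, therefore preserve every polynomial relation over $\overline{\mathbf Q}$ among the $X_j^\alpha$ and the Hecke operators. They commute with the trace, since $\overline{\mathbf Q}(X_j^\alpha)$ is algebraically closed in $\mathcal F$. This gives
$$\tau\big(c(n,\alpha)w(n,\alpha)^j\big)=(\varepsilon\omega^{-j})(n)^{-1}c(n,-\alpha)\,w(n,-\alpha)^j.$$
Dividing the case $j=1$ by the case $j=0$, we find
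$$\tau(w(n,\alpha))=n/w(n,\alpha).$$
Thus $n/w(n,\alpha)$ is an algebraic integer of house $\sqrt n$.

### 6.3. Specializing in weight one

The curve $\mathbf I_{-h}$ has infinitely many torsion points in the boundary annulus. At these points the two Sen weights coincide, by Theorem 10. By Lemma 3, we may choose one whose representation is irreducible with infinite projective image. Twist it by $\chi^h$, and call the resulting point $y$.

Specialize (7) with $j=-h$ and multiply by $n^h$. The result is
$$\sum_\alpha c(n,\alpha)\big(n/w(n,\alpha)\big)^h\zeta_\alpha,\qquad\zeta_\alpha\in\mu_{p^\infty}.$$
It is an algebraic integer of $F'$ of house $O(n^C)$.

On the other hand, it equals $\sum_{i=1}^m b_i(T_n)$, where $m=[\mathcal L:\mathcal F]$ and the $b_i$ are the eigensystems obtained by specializing the $m$ embeddings of $\mathcal L$. They all satisfy the same Hecke relations, and one of them is $y$. So for every integral polynomial $t$ in the $T_n$, all the power sums $\sum_ib_i(t)^r$ are algebraic integers of $F'$. Hence $y(t)$ is an algebraic integer of degree at most $m$ over $F'$. For $t=T_n$, the first $m$ power sums have polynomially bounded house, so $\|a_n(y)\|\le n^C$.

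By the primitive element theorem, the $a_n(y)$ lie in a finite extension of $F$. Theorem 4 and Remark 5 show that $y$ is classical. Its Hodge–Tate weights are equal, so it is a twist of a form of weight one. By Deligne–Serre [DS] it has finite projective image. This contradicts the choice of $y$ and proves Theorem 1. ∎

**Remark 16.** The argument is ineffective and gives no rate of growth. The hypothesis that $p$ is odd is used in normalizing the Nebentypus, in taking square roots of characters, and in the description (3) of the local types.
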